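\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\vp}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Sidon sets, metric entropy and the Bourgain--Milman theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bourgain and Milman showed that a translation invariant space of continuous functions on a compact Abelian group either has a Sidon spectrum or contains the spaces $\ell_\infty^k$ uniformly. We prove this dichotomy for two-sided invariant spaces on an arbitrary compact group. We also give it a polynomial form, which appears to be new even for the circle: up to numerical factors, the dimension of the largest $2$-isomorphic copy of $\ell_\infty^k$ lies between two fixed powers of the Sidon constant. The main tool is a characterization of non-commutative Sidon sets by metric entropy.
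\end{abstract}

\noindent Throughout, $G$ is a compact group, $\widehat G$ is its unitary dual, and $d_\pi$ is the degree of $\pi\in\widehat G$. To a finite set $A\subset\widehat G$ we attach
$$M_A=\bigoplus_{\pi\in A}M_{d_\pi},\qquad \pi_A=\bigoplus_{\pi\in A}\pi,\qquad
\tau(a)=\sum_{\pi\in A}d_\pi\tr a_\pi,\qquad n(A)=\tau(1)=\sum_{\pi\in A}d_\pi^2 .$$
For $a\in M_A$ we write $\|a\|$ for the operator norm, $\|a\|_p=\tau(|a|^p)^{1/p}$, and $f_a(t)=\tau(a\pi_A(t))$. Thus
$$\|a\|_2=\|f_a\|_{L_2(G)}\le\|f_a\|_\infty\le\|a\|_1\le n(A)^{1/2}\|a\|_2 .$$
For $\Lambda\subset\widehat G$, let $C_\Lambda\subset C(G)$ be the closed span of the $f_a$ with $a\in M_A$ and $A\subset\Lambda$ finite. These spaces are exactly the closed subspaces of $C(G)$ invariant under left and right translations. The Sidon constant $S(\Lambda)$ is the least $S\le\infty$ such that $\|a\|_1\le S\|f_a\|_\infty$ for all such $a$, and $\Lambda$ is a Sidon set if $S(\Lambda)<\infty$. The letters $K,c$ stand for positive numerical constants, which may change from line to line.

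We are concerned with the following result from \cite{BM}.

\begin{thm}[Bourgain--Milman]\label{tbm}
Assume that $G$ is Abelian. Then $\Lambda\subset\widehat G$ is a Sidon set if and only if $C_\Lambda$ has finite cotype.
\end{thm}

Recall that a Banach space $X$ has cotype $q$, where $2\le q<\infty$, if there is $C$ such that
$$\Big(\sum\|x_i\|^q\Big)^{1/q}\le C\,\E\Big\|\sum\sigma_ix_i\Big\|$$
for all finite families in $X$, the $\sigma_i$ being independent random signs. The least $C$ is denoted $C_q(X)$. In the Abelian case a Sidon set spans $\ell_1$, which has cotype $2$. Theorem \ref{tbm} therefore says that an invariant space has either the best cotype or none.

To our knowledge, the corresponding question for non-Abelian groups has remained open. We answer it in the following quantitative form.

\begin{thm}\label{main}
Let $G$ be any compact group, and let $\Lambda\subset\widehat G$, $k\ge2$ and $0<\vp\le1$.
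\begin{itemize}
\item[(a)] If $S(\Lambda)>k^{K/\vp}$, there are $f_1,\dots,f_k\in C_\Lambda$ such that
\begin{equation}\label{cube}
\|f_1\|_\infty=\dots=\|f_k\|_\infty=1\quad\text{and}\quad |f_1|+\dots+|f_k|\le1+\vp\ \text{ on }G .
\end{equation}
\item[(b)] Conversely, if such functions exist, then $k\le KS(\Lambda)^2$.
\end{itemize}
\end{thm}

Functions satisfying \eqref{cube} with $\vp<1$ span a copy of $\ell_\infty^k$. Indeed, evaluating at a point where $|f_i|=1$ gives
$$(1-\vp)\max|z_i|\le\Big\|\sum z_if_i\Big\|_\infty\le(1+\vp)\max|z_i|\qquad(z\in\mathbb C^k).$$

The group enters the proof through its metric entropy. Call $T\subset G$ \emph{$(A,\beta)$-separated} if $\|\pi_A(s)-\pi_A(t)\|>\beta$ for all $s\ne t$ in $T$, and let $H(A,\beta)$ be the logarithm of the largest cardinality of such a set.

\begin{thm}\label{ent}
Let $0<\alpha,\beta\le1$ and suppose that
\begin{equation}\label{hyp}
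H(A,\beta)\ge\alpha\, n(A)-1\quad\text{for every finite }A\subset\Lambda .
\end{equation}
Then
$$S(\Lambda)\le K\big(\alpha^{-1}\log(4/\beta)\big)^6 .$$
Conversely, if $S=S(\Lambda)<\infty$, then \eqref{hyp} holds with $\alpha=c/S^2$ and $\beta=1/(2S)$.
\end{thm}

\begin{cor}\label{equiv}
For any compact group $G$ and any $\Lambda\subset\widehat G$, the following are equivalent.
\begin{itemize}
\item[(i)] $\Lambda$ is a Sidon set.
\item[(ii)] $C_\Lambda$ is isomorphic to a subspace of the predual of a von Neumann algebra.
\item[(iii)] $C_\Lambda$ has cotype $2$.
\item[(iv)] $C_\Lambda$ has finite cotype.
\item[(v)] For some $k$, no subspace of $C_\Lambda$ is $2$-isomorphic to $\ell_\infty^k$.
\item[(vi)] Condition \eqref{hyp} holds for some $\alpha,\beta\in(0,1]$.
\end{itemize}
Moreover $S(\Lambda)\le(2C_q(C_\Lambda))^{Kq}$ for every $2\le q<\infty$.
\end{cor}

\begin{proof}
Under (i), $C_\Lambda$ is isomorphic to an $\ell_1$-sum of trace classes, which gives (ii). Preduals of von Neumann algebras have cotype $2$ with a numerical constant \cite{TJ}, so (ii) implies (iii). The implications (iii)$\Rightarrow$(iv)$\Rightarrow$(v) are clear, and (v)$\Rightarrow$(i) is Theorem \ref{main}(a) with $\vp=1/3$. Theorem \ref{ent} gives (i)$\Leftrightarrow$(vi).

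For the last assertion put $C=C_q(C_\Lambda)$. With $\vp=1$, \eqref{cube} forces $k^{1/q}\le2C$. So \eqref{cube} is impossible for $k=\lfloor(2C)^q\rfloor+1\le(2C)^{2q}$, and Theorem \ref{main}(a) bounds $S(\Lambda)$.
\end{proof}

\begin{rem}
In particular, the Banach space $C_\Lambda$ determines whether $\Lambda$ is Sidon. If $C_\Lambda$ embeds isomorphically into $C_{\Lambda'}$, where $\Lambda'$ is a Sidon set for any other compact group, then $\Lambda$ is Sidon.
\end{rem}

For Abelian groups, Varopoulos \cite{Va} proved that $\Lambda$ is Sidon if $C_\Lambda$ is isomorphic to $\ell_1$. Kwapie\'n and Pe{\l}czy\'nski \cite{KP} and Pisier \cite{P1} weakened the assumption to cotype $2$, and Theorem \ref{tbm} completed this line of work. The Abelian case of (i)$\Leftrightarrow$(vi) is due to Pisier \cite{P4}; see also Bourgain \cite{Bo}.

For non-Abelian groups, the characterization of Sidon sets by random Fourier series goes back to Rider and Pisier \cite{Ri,P3,P6}. Breuillard and Pisier \cite{BP} derived from it an entropy criterion for a single representation, that is, for local Sidon sets. Theorem \ref{ent} treats arbitrary sets. Its logarithmic dependence on $\beta$ is essential for us.

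Our overall scheme is that of Bourgain and Milman, of which there is an account in \cite{LQ}. One starts from a finite set with Sidon constant $S$, finds a large subspace at distance $O(S)$ from a Euclidean space, and applies Maurey's covering argument \cite{P2} to its dual. One must then control a Rademacher projection. Bounding it by the $K$-convexity constant costs a factor $\log S$, which would lead only to $k=S^{c/\log\log S}$ in Theorem \ref{main}. We avoid this loss in \S\ref{s1} by first conditioning on a small random set of coordinates. The harmonic analysis is in \S\ref{s2} and \S\ref{s3}, and the two theorems are proved in \S\ref{s4}.

\section{On cubes in subspaces of $\ell_\infty^N$}\label{s1}

In this section the scalars are real. The first step below is Maurey's argument. The last is a selection of the kind Talagrand \cite{Ta} used for the Alon--Milman theorem \cite{AM}.

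\begin{pro}\label{pcube}
Let $Y\subset\ell_\infty^N$ be a subspace of dimension $r$, with a Euclidean norm $|\cdot|$ such that $|x|\le\|x\|\le D|x|$ on $Y$. Let $m\ge2^{12}$ and $p\ge1$ be integers satisfying
$$(2N)^m<2^r\quad\text{and}\quad D^4\le m^p .$$
Then $Y$ contains unit vectors $z_1,\dots,z_k$, with $k\ge\sqrt m/16$, such that $\|\sum\pm z_i\|\le216p$ for all choices of signs.
\end{pro}

\begin{proof}
\emph{Step 1.} The unit ball $B_{Y^*}$ is the convex hull of a set $V$ of at most $2N$ points. We claim that there are $y_1,\dots,y_m\in V$ with
\begin{equation}\label{mau}
\E\Big\|\sum\sigma_iy_i\Big\|\ge m/4 .
\end{equation}
Suppose not. Given $y\in B_{Y^*}$, take independent $V$-valued variables $y_1,\dots,y_m$ of mean $y$. By symmetrization,
$$\E\Big\|y-\frac1m\sum y_i\Big\|\le\frac2m\,\E\Big\|\sum\sigma_iy_i\Big\|\le\frac12 .$$
Hence $B_{Y^*}$ is covered by $(2N)^m$ balls of radius $1/2$. Comparing volumes gives $(2N)^m\ge2^r$, a contradiction.

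Fix $y_1,\dots,y_m$ as in \eqref{mau}. For each $\sigma\in\{-1,1\}^m$ choose $F(\sigma)\in B_Y$ norming $\sum\sigma_iy_i$, and expand
$$F(\sigma)=\sum_{I\subset\{1,\dots,m\}}\sigma_Ix_I,\qquad\sigma_I=\prod_{i\in I}\sigma_i .$$
Write $x_i=x_{\{i\}}$. Then $\|x_i\|\le1$, and $\sum y_i(x_i)\ge m/4$ by \eqref{mau}. So at least $m/8$ indices satisfy $\|x_i\|\ge1/8$; call these indices good. By Parseval's identity,
\begin{equation}\label{pars}
\sum_I|x_I|^2\le1\qquad\text{and}\qquad\sum_iy(x_i)^2\le1\quad(y\in B_{Y^*}).
\end{equation}

\emph{Step 2.} Let $\delta=m^{-1/2}$. Let $\delta_1,\dots,\delta_m$ be independent $\{0,1\}$-valued variables of mean $\delta$, independent of $\sigma$, and put $J=\{i:\delta_i=1\}$. Set
$$P_J=\sum_{I\subset J,\ |I|\le p}\sigma_Ix_I,\qquad Q_J=\sum_{I\subset J,\ |I|>p}\sigma_Ix_I .$$
The sum $P_J+Q_J$ is a conditional expectation of $F$, so it takes its values in $B_Y$. Averaging over both $J$ and $\sigma$, and using \eqref{pars}, we get
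$$\E\|Q_J\|^2\le D^2\sum_{|I|>p}\delta^{|I|}|x_I|^2\le D^2m^{-p/2}\le1 .$$
Thus $\E\|P_J\|\le2$.

For fixed $J$, consider the polynomial
$$\rho\longmapsto\sum_{I\subset J,\ |I|\le p}\rho^{|I|}\sigma_Ix_I$$
with values in $L_1(\{-1,1\}^m;Y)$. For $-1\le\rho\le1$ its value is the convolution of $P_J$ with the probability density $\prod(1+\rho\sigma_i)$, so it has norm at most $\E_\sigma\|P_J\|$. By Bernstein's inequality, the derivative at $0$ has norm at most $p\,\E_\sigma\|P_J\|$. Averaging over $J$ yields
\begin{equation}\label{lin}
\E\Big\|\sum\delta_i\sigma_ix_i\Big\|\le2p .
\end{equation}

\emph{Step 3.} Let $W=\sup_{y\in B_{Y^*}}\sum\delta_i|y(x_i)|$. We use \eqref{pars} and symmetrization, then the contraction principle \cite[Theorem 4.12]{LT}, and finally \eqref{lin}:
$$\E W\le\delta\sqrt m+2\,\E\sup_{y\in B_{Y^*}}\Big|\sum\delta_i\sigma_i|y(x_i)|\Big|
\le1+4\,\E\Big\|\sum\delta_i\sigma_ix_i\Big\|\le9p .$$
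So $\PP(W>27p)\le1/3$. The number of good indices in $J$ has mean $\mu\ge\sqrt m/8\ge8$ and variance at most $\mu$. It is therefore at least $\mu/2$ with probability at least $1/2$.

Hence some $J$ has $W\le27p$ and contains at least $\sqrt m/16$ good indices. The vectors $x_i/\|x_i\|$, for good $i\in J$, have the required property.
\end{proof}

\section{Metric entropy in the operator norm}\label{s2}

Fix a finite set $A\subset\widehat G$ and put $n=n(A)$. We first show that the scale at which entropy is measured matters only logarithmically. For Abelian groups, compare \cite{Bo}.

\begin{lem}\label{scale}
For $0<\beta\le1$ we have $H(A,\beta)\le\log_2(4/\beta)\,H(A,1/8)$.
\end{lem}

\begin{proof}
Equip $G$ with the invariant pseudo-metric $\|\pi_A(s)-\pi_A(t)\|$. All balls are closed. Put $N_0=\exp H(A,1/8)$, so that $G$ is covered by $N_0$ balls of radius $1/8$.

Let $p\ge1$ be an integer and $r=1/(2p)$. If $u,v$ are unitaries within distance $r$ of $1$, each term of
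$$u^p-v^p=\sum_{i=0}^{p-1}u^i(u-v)v^{p-1-i}$$
differs from $u-v$ by at most $(p-1)r\|u-v\|$. Therefore
$$\|u^p-v^p\|\ge\frac p2\,\|u-v\| .$$
It follows that $t\mapsto t^p$ maps any $(A,r/2)$-separated subset of the ball of radius $r$ about $1$ injectively onto an $(A,1/8)$-separated set. By invariance, every ball of radius $r$ is covered by $N_0$ balls of radius $r/2$.

By induction, $G$ is covered by $N_0^j$ balls of radius $2^{-j-2}$ for every $j\ge1$. For $j=\lfloor\log_2(4/\beta)\rfloor$, each such ball contains at most one point of an $(A,\beta)$-separated set.
\end{proof}

\begin{lem}\label{norming}
Suppose $S(A)\le S$, and let $T$ be a maximal $(A,1/(2S))$-separated set. Then $\|f\|_\infty\le2\max_T|f|$ for all $f\in C_A$.
\end{lem}

\begin{proof}
Every $s\in G$ is within distance $1/(2S)$ of some $t\in T$, and then
$$|f_a(s)-f_a(t)|\le\|a\|_1/(2S)\le\|f_a\|_\infty/2 .\qedhere$$
\end{proof}

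Let $g=(g_\pi)_{\pi\in A}$ be the Gaussian element of $M_A$ with density proportional to $b\mapsto\exp(-\|b\|_2^2)$. The entries of the $g_\pi$ are independent complex Gaussians, those of $g_\pi$ having variance $1/d_\pi$. We recall the standard facts
$$\E|\tau(bg)|^2=\|b\|_2^2,\qquad\E gg^*=\E g^*g=1,\qquad\E\|g_\pi\|\le K .$$
Also $\E\|g\|_2^2=n$ and $\E\|g\|_4^4=2n$, so H\"older's inequality gives
\begin{equation}\label{l1}
\E\|g\|_1\ge n/\sqrt2 .
\end{equation}

The next lemma lets us pass from the operator norm to $\|\cdot\|_2$. For a single matrix block this step appears in \cite{BP}. We use the Gaussian shift proof of the dual Sudakov inequality (see \cite[\S3.3]{LT}), which works for any number of blocks.

\begin{lem}\label{sud}
There is a numerical constant $K_0$ with the following property. If $r\ge K_0$, and if $b_1,\dots,b_N$ lie in a $\|\cdot\|_2$-ball of radius $\sqrt n$ and satisfy $\|b_i-b_j\|>r$ for $i\ne j$, then $\log N\le K_0r^{-2/3}n$.
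\end{lem}

\begin{proof}
We may assume that the ball is centered at $0$. Put $\rho=r^{2/3}$ and $B=\{b:\|b\|\le\rho\}$. By independence and Markov's inequality, for $\rho\ge2K$,
$$\PP(g\in B)\ge(1-K/\rho)^{|A|}\ge e^{-2Kn/\rho}.$$
Let $x_i=2\rho b_i/r$. The sets $x_i+B$ are disjoint, and $\|x_i\|_2^2\le4n/\rho$. Since $B$ is symmetric,
$$\PP(g\in x_i+B)\ge e^{-\|x_i\|_2^2}\,\PP(g\in B)\ge e^{-(4+2K)n/\rho}.$$
Summing over $i$ proves the lemma.
\end{proof}

\section{Gaussian Fourier series}\label{s3}

For $a$ in the center of $M_A$, the Gaussian process $(f_{ag}(t))_{t\in G}$ has the invariant pseudo-metric
$$\Delta_a(s,t)=\big(\E|f_{ag}(s)-f_{ag}(t)|^2\big)^{1/2}=\|a(\pi_A(s)-\pi_A(t))\|_2 .$$
Let $N_a(r)$ be the least number of $\Delta_a$-balls of radius $r$ covering $G$. Fernique's lower bound for stationary processes \cite{Fe}, which is valid on all compact groups \cite{MP}, states that
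\begin{equation}\label{fer}
\int_0^\infty\sqrt{\log N_a(r)}\,dr\le K\,\E\|f_{ag}\|_\infty .
\end{equation}

We also need Rider's theorem that randomly Sidon sets are Sidon \cite{Ri,P6}, with a polynomial constant. Such estimates are due to Pisier \cite{P5,P6}. For completeness we prove the version we use, combining Drury's convolution device \cite{Dr} with the Mehler kernel as in \cite{P5}.

\begin{lem}\label{rider}
Let $R\ge1$ and assume that $\tau(a)\le R\,\E\|f_{ag}\|_\infty$ for every central $a\ge0$ in $M_A$. Then $S(A)\le3R^3$.
\end{lem}

\begin{proof}
Let $X$ be $M_A$ with the norm $a\mapsto\|f_a\|_\infty$, and let $\|\cdot\|_*$ be the dual norm for the pairing $\tau(ab)$. The unit ball of $\|\cdot\|_*$ is the absolutely convex hull of $\pi_A(G)$. So this norm is submultiplicative and invariant under adjoints. With $S=S(A)$ we have
$$\|b\|\le\|b\|_*\le S\|b\|,\qquad S=\sup\{\|v\|_*:v\in M_A\text{ unitary}\}.$$

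For central $a$, the variables $ag^*$ and $|a|g$ have the same law. Hence $ag^*\mapsto\tau(a)$ is a functional of norm at most $R$ on a subspace of $L_1(X)$. By the Hahn--Banach theorem there is a measurable $F:M_A\to M_A$ with
\begin{equation}\label{hb}
\|F(g)\|_*\le R\ \text{ a.s.},\qquad\E\,\tau(ag^*F(g))=\tau(a)\quad(a\text{ central}).
\end{equation}
Both properties persist if $F$ is replaced by
$$g\longmapsto\bar z\,\pi_A(s)^{-1}F\big(z\pi_A(s)g\pi_A(t)\big)\pi_A(t)^{-1}\qquad(|z|=1,\ s,t\in G).$$
After averaging over $z,s,t$, we may assume that $F$ commutes with all the maps $g\mapsto z\pi_A(s)g\pi_A(t)$.

These maps are orthogonal, so they also commute with each term of the Hermite expansion $F=\sum_{j\ge0}F_j$. Taking $z=-1$ shows that $F_j=0$ for even $j$. Taking $z=i$ shows that $F_1$ is complex linear. Since $\pi_A(G)$ spans $M_A$, the map $F_1$ commutes with all left and right multiplications. Hence $F_1(g)=bg$ with $b$ central, and \eqref{hb} forces $b=1$.

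Now fix a unitary $v\in M_A$, let $\delta=1/(2R)$, and let $\tilde g$ be an independent copy of $g$. Put
$$w=\E\Big[F(g)\,F\big(\delta v^*g+\sqrt{1-\delta^2}\,\tilde g\big)^*\Big].$$
Then $\|w\|_*\le R^2$. By Mehler's formula and orthogonality,
$$w=\sum_j\delta^j\,\E\big[F_j(g)F_j(v^*g)^*\big]=\delta v+w',$$
where $w'$ collects the terms with $j\ge3$. The operator Cauchy--Schwarz inequality gives
$$\|w'\|\le\delta^3\Big\|\sum_j\E F_j(g)F_j(g)^*\Big\|=\delta^3\|\E F(g)F(g)^*\|\le\delta^3R^2 .$$
Therefore $\|v\|_*\le R^2/\delta+S\delta^2R^2=2R^3+S/4$. Taking the supremum over $v$ finishes the proof.
\end{proof}

\section{Proofs}\label{s4}

\begin{proof}[Proof of Theorem \ref{ent}]
By Lemma \ref{scale}, condition \eqref{hyp} remains true when $(\alpha,\beta)$ is replaced by $(\alpha/\log_2(4/\beta),1/8)$. So it suffices to treat $\beta=1/8$ and to prove that $S(A)\le K\alpha^{-6}$ for each finite $A\subset\Lambda$.

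Choose $\eta=c\alpha^{3/2}$ so that $r=1/(8\eta)$ satisfies $r\ge K_0$ and $K_0r^{-2/3}\le\alpha/4$. Let $B\subset A$ satisfy $n(B)\ge4/\alpha$. By \eqref{hyp} there is a $(B,1/8)$-separated set with at least $e^{3\alpha n(B)/4}$ points. By Lemma \ref{sud}, a $\|\cdot\|_2$-ball of radius $\eta\sqrt{n(B)}$ contains the images of at most $e^{\alpha n(B)/4}$ of them. Hence at least $e^{\alpha n(B)/2}$ such balls are needed to cover $\pi_B(G)$.

Let $a\ge0$ be central in $M_A$. Enumerate $A=\{\pi_1,\pi_2,\dots\}$ so that the corresponding values of $a$ satisfy $a_1\ge a_2\ge\cdots$. Put $B_j=\{\pi_1,\dots,\pi_j\}$, $n_j=n(B_j)$ and $n_0=0$. Then
$$\tau(a)=\sum_ja_j(n_j-n_{j-1}),\qquad\Delta_a(s,t)\ge a_j\|\pi_{B_j}(s)-\pi_{B_j}(t)\|_2 .$$
Whenever $n_j\ge4/\alpha$, the preceding paragraph gives
$$\log N_a(r)\ge\alpha n_j/2\qquad(0<r\le\eta a_j\sqrt{n_j}).$$
For these $j$, the disjoint rectangles
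$$\big(0,\eta a_j\sqrt{n_j}\,\big]\times\Big(\sqrt{\alpha n_{j-1}/2},\sqrt{\alpha n_j/2}\,\Big]$$
lie below the graph of $\sqrt{\log N_a}$. Since $\sqrt{n_j}(\sqrt{n_j}-\sqrt{n_{j-1}})\ge(n_j-n_{j-1})/2$, adding their areas and using \eqref{fer} gives
$$\sum_{j:\ n_j\ge4/\alpha}a_j(n_j-n_{j-1})\le\frac K{\eta\sqrt\alpha}\,\E\|f_{ag}\|_\infty\le K\alpha^{-2}\,\E\|f_{ag}\|_\infty .$$
The other indices contribute at most $4a_1/\alpha$ to $\tau(a)$, and $a_1\le\|a\|_2\le K\,\E|f_{ag}(1)|$. Thus Lemma \ref{rider} applies with $R=K\alpha^{-2}$, and $S(A)\le K\alpha^{-6}$.

For the converse, let $A\subset\Lambda$ be finite, put $n=n(A)$, and take $T$ as in Lemma \ref{norming}. Each $f_g(t)$ is Gaussian with variance $n$. By \eqref{l1},
$$\frac n{\sqrt2\,S}\le\E\|f_g\|_\infty\le2\,\E\max_T|f_g|\le K\sqrt{n(1+\log|T|)} .$$
This gives $H(A,1/(2S))\ge cn/S^2-1$.
\end{proof}

\begin{pro}\label{iso}
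There are numerical constants $S_0$ and $L>1$ with the following property. If $\Lambda$ is finite and $S=S(\Lambda)\ge S_0$, then $C_\Lambda$ contains at least $S^{1/17}$ functions $f_i$ of norm $1$ such that $\sum|f_i|\le L$ on $G$.
\end{pro}

\begin{proof}
Take $\alpha=S^{-1/7}$ and $\beta=1/(2S)$. For large $S$ we have $S>K(S^{1/7}\log(8S))^6$, so by Theorem \ref{ent} condition \eqref{hyp} fails for some $A\subset\Lambda$. Put $n=n(A)$. Lemma \ref{norming} provides $T\subset G$ with
\begin{equation}\label{small}
1+\log|T|<S^{-1/7}n,\qquad\|f\|_\infty\le2\max_T|f|\quad(f\in C_A).
\end{equation}
Define
$$\|f\|_T=\max_{t\in T}\max\big(|\Re f(t)|,|\Im f(t)|\big).$$
On $C_A$ we have $\|f\|_T\le\|f\|_\infty\le3\|f\|_T$. With this norm, $C_A$ is a subspace of the real space $\ell_\infty^{N}$, where $N=2|T|$.

On the unit sphere of $(M_A,\|\cdot\|_2)$, the norm $\|\cdot\|_1$ is at most $\sqrt n$, and by \eqref{l1} its mean is at least $\sqrt{n/2}$. Milman's form of Dvoretzky's theorem (see \cite{FLM}) says that a norm on $\mathbb R^d$ with maximum $b$ and mean $M$ on the sphere is at least $M/2$ on the sphere of some subspace of dimension at least $c(M/b)^2d$. So there is a real subspace $E\subset M_A$ of dimension $r\ge cn$ on which $\|a\|_1\ge\sqrt n\,\|a\|_2/3$. For $a\in E$,
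$$\frac{\sqrt n}{9S}\,\|a\|_2\le\frac{\|a\|_1}{3S}\le\|f_a\|_T\le\sqrt n\,\|a\|_2 .$$

We apply Proposition \ref{pcube} to $Y=\{f_a:a\in E\}$ with the norm $\|\cdot\|_T$ and
$$D=9S,\qquad m=\lceil S^{1/8}\rceil,\qquad p=33 .$$
If $S_0$ is large enough, then $m\ge2^{12}$ and $D^4\le m^p$, and \eqref{small} gives
$$m\log(2N)\le2mS^{-1/7}n<r\log2 .$$
We obtain at least $\sqrt m/16\ge S^{1/17}$ functions $h_i\in C_A$ with $\|h_i\|_\infty\ge1$ and $\|\sum\pm h_i\|_\infty\le3\cdot216p$ for all signs. Treating real and imaginary parts separately, we get $\sum|h_i|\le6\cdot216p=:L$ on $G$. Take $f_i=h_i/\|h_i\|_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Since $S(\Lambda)$ is the supremum of the constants of its finite subsets, we may assume that $\Lambda$ is finite. We use James's blocking argument \cite{Ja}. Let
$$\kappa(k)=\min\Big\{\Big\|\sum_{i=1}^k|f_i|\Big\|_\infty:\ f_i\in C_\Lambda,\ \|f_i\|_\infty=1\Big\}.$$
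This is non-decreasing in $k$, and we claim that $\kappa(kl)\ge\kappa(k)\kappa(l)$.

Split $kl$ functions $f_i$ of norm $1$ into $k$ blocks of size $l$. In the $j$th block, $\sum|f_i|\ge\kappa(l)$ at some point. So a combination $h_j$ of the functions in this block, with coefficients of modulus $1$, has norm at least $\kappa(l)$. The claim follows from
$$\kappa(k)\kappa(l)\le\Big\|\sum|h_j|\Big\|_\infty\le\Big\|\sum|f_i|\Big\|_\infty .$$

Put $\nu=\lceil\log L/\log(1+\vp)\rceil$, so that $\nu=O(1/\vp)$. If the constant $K$ in the statement is large enough, the assumption gives $S(\Lambda)\ge\max(S_0,k^{17\nu})$. By Proposition \ref{iso},
$$\kappa(k)^\nu\le\kappa(k^\nu)\le L\le(1+\vp)^\nu .$$
This is \eqref{cube}.

(b) We may assume that $S(\Lambda)<\infty$. Then $C_\Lambda$ is $S(\Lambda)$-isomorphic to an $\ell_1$-sum of trace classes, so $C_2(C_\Lambda)\le KS(\Lambda)$ by \cite{TJ}. Applying the cotype inequality to \eqref{cube} gives $\sqrt k\le2KS(\Lambda)$.
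\end{proof}

\section{Invariant subspaces}\label{s5}

Any lower bound for a Sidon constant now produces almost isometric copies of $\ell_\infty^k$. Here is an example.

\begin{cor}
Let $\pi\in\widehat G$ have an image that is finite, or amenable as a discrete group. Let $k\ge2$ and $0<\vp\le1$. If $d_\pi\ge k^{K/\vp}$, then the coefficient space $C_{\{\pi\}}$ contains functions satisfying \eqref{cube}.
\end{cor}

\begin{proof}
Write $d=d_\pi$. Using Jordan's theorem, Breuillard and Pisier \cite{BP} show that the mean of $\sup_{t\in G}|\tr(u\pi(t))|$ over $u\in U(d)$ is at most $K\sqrt{d\log d}$. Since $\tr|u|=d$, this gives $S(\{\pi\})\ge c\sqrt{d/\log d}$, and Theorem \ref{main} applies.
\end{proof}

In particular, on a profinite group every two-sided invariant subspace of finite cotype is isomorphic to $\ell_1(I)$ for some set $I$. Indeed, its spectrum is a Sidon set of bounded degree. That Sidon sets of profinite groups have bounded degree was first shown by Hutchinson \cite{Hu}.

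\begin{rem}[One-sided invariance is not enough]
Let $W_d$ be the group of signed permutation matrices of size $d$, and let $G=\prod_{d\ge1}W_d$. Fix $2<q<\infty$ and put $w_d=(j^{1/q-1})_{j\le d}$. The finite sums
$$t\longmapsto\sum_d\langle t_dw_d,x_d\rangle\qquad(x_d\in\mathbb C^d)$$
form a left invariant subspace of $C(G)$. For real $x_d$, the supremum norm of such a sum is $\sum_d\sum_jj^{1/q-1}x_d^*(j)$, where $x_d^*$ is the decreasing rearrangement of $|x_d|$. So the closure is isomorphic to the $\ell_1$-sum of the Lorentz spaces $\ell_{q,1}^d$. This space has finite cotype, but it does not have cotype $2$.
\end{rem}

\begin{rem}[On the exponents]
If $G$ is finite of order $k$ and $\Lambda=\widehat G$, then $C_\Lambda=\ell_\infty^k$ and $S(\Lambda)\le\sqrt k$. So the exponent $2$ in Theorem \ref{main}(b) cannot be lowered. By (b), a power of $k$ is also necessary in (a). We have not tried to optimize the exponent $1/17$ in Proposition \ref{iso}, and we do not know whether it can be taken arbitrarily close to $2$.
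\end{rem}

\end{document}
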